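# The Rubinstein–Sternberg equation past singularities, and De Giorgi's modified conjecture in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of the mass-conserving Allen–Cahn equation of Rubinstein and Sternberg subconverge, past all singularities, to an integral varifold solution of volume-preserving mean curvature flow. The result holds in every dimension and assumes neither convergence of the energy nor well-prepared data. We use the approach of Mugnai and Röger to perturbed Allen–Cahn equations. It rests on a static compactness theorem that was known only in dimensions two and three. We prove that theorem in all dimensions by means of an integral form of Modica's gradient inequality. This also settles De Giorgi's modified conjecture on the Willmore functional in all dimensions.

## 1. Results

Throughout, $n\ge2$, $\varepsilon$ runs through a sequence tending to $0$, and balls $B_r$ are closed. Put
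$$a(u)=1-u^2,\qquad W=\tfrac12a^2,\qquad G(u)=u-\tfrac13u^3,\qquad \sigma=\int_{-1}^1a=\tfrac43 .$$
For a function $u$ define
$$e=\frac\varepsilon2|\nabla u|^2+\frac{W(u)}\varepsilon,\qquad \xi=\frac\varepsilon2|\nabla u|^2-\frac{W(u)}\varepsilon,\qquad w=-\varepsilon\Delta u+\frac{W'(u)}\varepsilon,$$
$$\mathcal E_\varepsilon(u)=\int_\Omega e,\qquad \mathcal W_\varepsilon(u)=\frac1\varepsilon\int_\Omega w^2 .$$
For a sequence $u_\varepsilon$ we write $e_\varepsilon,\xi_\varepsilon,w_\varepsilon$ and $\mu_\varepsilon=e_\varepsilon\,dx$.

A measure is *$\sigma$-integral* if it equals $\sigma N\,\mathcal H^{n-1}\llcorner\Sigma$, where $\Sigma$ is countably rectifiable and $N$ takes positive integer values. Following [MR08], a family $(\mu^t)$, with $\mu=\mu^t dt$, is an *$L^2$-flow with velocity $V$* if:

- for a.e. $t$, $\mu^t$ is $\sigma$-integral and has a weak mean curvature vector $H(t,\cdot)$;
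- $H,V\in L^2(\mu)$, and $V$ is normal to $\mu^t$;
- for all $\phi\in C_c^1((0,T)\times\Omega)$,
$$\Big|\int(\partial_t\phi+V\cdot\nabla\phi)\,d\mu\Big|\le C\|\phi\|_\infty. \tag{1}$$

### 1.1 The Rubinstein–Sternberg equation

Rubinstein and Sternberg [RuS] introduced
$$\varepsilon\partial_tu_\varepsilon=\varepsilon\Delta u_\varepsilon-\frac{W'(u_\varepsilon)}\varepsilon+\lambda_\varepsilon(t),\qquad \lambda_\varepsilon=\frac1{\varepsilon|\Omega|}\int_\Omega W'(u_\varepsilon), \tag{2}$$
and formally derived volume-preserving mean curvature flow from it. Convergence is known under radial symmetry (Bronsard–Stoth [BS]), while a smooth limit flow exists (Chen–Hilhorst–Logak [CHL]), and under an assumption of energy convergence (Laux–Simon [LS]).

Takasao [Ta17, Ta23] proved unconditional convergence to $L^2$-flows for modified equations, in which the multiplier is weighted by $\sqrt{2W(u)}$. The introduction of [Ta23] states unconditional convergence for (2) itself as an open problem. The obstacle named there is the lack of a bound on $\int\mathcal W_\varepsilon\,dt$.

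**Theorem A.** Let $\Omega$ be a flat torus, or a bounded connected smooth domain in $\mathbb R^n$ with Neumann conditions. Let $u_\varepsilon$ be smooth solutions of (2) on $[0,T]$, where $T<\infty$ is arbitrary, and suppose
$$\mathcal E_\varepsilon(u_\varepsilon(0))\le\Lambda,\qquad \Big|\frac1{|\Omega|}\int_\Omega u_\varepsilon(0)\Big|\le m_0<1. \tag{3}$$
Then the following hold along a subsequence.

**(a)** $u_\varepsilon\to2\chi_{E_t}-1$ in $C([0,T];L^1(\Omega))$, where the sets $E_t$ have finite perimeter and constant volume. Also $\lambda_\varepsilon\rightharpoonup\lambda$ in $L^2(0,T)$.

**(b)** $\xi_\varepsilon\to0$ in $L^1_{\rm loc}((0,T)\times\Omega)$. For a.e. $t$, the energy measures converge to a $\sigma$-integral measure $\mu^t=\sigma N\mathcal H^{n-1}\llcorner\Sigma_t$ with $\partial^*E_t\subset\Sigma_t$.

**(c)** $(\mu^t)$ is an $L^2$-flow. With $\nu_{E_t}$ the outer normal, its velocity is
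$$V=H+\frac{2\lambda}{\sigma N}\,\nu_{E_t}\mathbf 1_{\partial^*E_t}\qquad\mu\text{-a.e.}$$

**(d)** $\partial_t\chi_{E_t}=V\cdot\nu_{E_t}\,\mathcal H^{n-1}\llcorner\partial^*E_t$ in distributions, and for a.e. $t$,
$$\frac{2\lambda}\sigma\int_{\partial^*E_t}\frac{d\mathcal H^{n-1}}N=-\int_{\partial^*E_t}H\cdot\nu_{E_t}\,d\mathcal H^{n-1}.$$

**(e)** For a.e. $t$, $\ \mu^t(\Omega)+\int_{(0,t)\times\Omega}|V|^2d\mu\le\liminf\mathcal E_\varepsilon(u_\varepsilon(0))$.

When $\Sigma_t=\partial^*E_t$ and $N=1$, (c) and (d) are the classical law. The factor $1/N$ also appears in [Ta23]. We do not exclude higher multiplicity, and we make no claim about the contact angle at $\partial\Omega$.

### 1.2 The static theorem

De Giorgi [DG] proposed a phase-field approximation of the Willmore functional. In the modified form of Bellettini and Paolini [BP], the conjecture says that $\mathcal E_\varepsilon+\mathcal W_\varepsilon$ $\Gamma$-converges, at sets with $C^2$ boundary, to $\sigma\int(1+|H|^2)\,d\mathcal H^{n-1}$. (De Giorgi's original functional behaves differently; see [BFP].) The upper bound is in [BP].

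To my knowledge, the best previous results on the lower bound and the underlying compactness problem are these.

- Röger and Schätzle [RöS] proved the conjecture, together with integrality of the limit measures, for $n=2,3$.
- In general dimension, integrality is known for critical points (Hutchinson–Tonegawa [HT]) and for $w_\varepsilon$ bounded in $W^{1,p}$ with $p>n/2$ (Tonegawa [To]).
- Nguyen and Wang [NW] proved integrality for uniformly bounded $u_\varepsilon$ when $w_\varepsilon/(\varepsilon|\nabla u_\varepsilon|)$ is bounded in $L^q(\varepsilon|\nabla u_\varepsilon|^2dx)$ with $q>n-1$.

The exponents in the next theorem do not depend on the dimension.

**Theorem B.** Let $\Omega\subset\mathbb R^n$ be open and $u_\varepsilon\in H^2_{\rm loc}(\Omega)$. Suppose $w_\varepsilon=f_\varepsilon+\theta_\varepsilon$ with
$$\mathcal E_\varepsilon(u_\varepsilon)+\varepsilon^{-1}\|f_\varepsilon\|_{L^2}^2+\|\theta_\varepsilon\|_{H^1}^2\le\Lambda .$$
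Pass to a subsequence with $u_\varepsilon\to u$ in $L^2_{\rm loc}$, $\theta_\varepsilon\rightharpoonup\theta$ in $H^1$ and $\mu_\varepsilon\rightharpoonup\mu$. Then:

**(i)** $\xi_\varepsilon\to0$ in $L^1_{\rm loc}$.

**(ii)** $\mu=\sigma N\mathcal H^{n-1}\llcorner\Sigma$ is $\sigma$-integral, and $\varepsilon\nabla u_\varepsilon\otimes\nabla u_\varepsilon\,dx\rightharpoonup\nu\otimes\nu\,\mu$, where $\nu$ is a unit normal to $\Sigma$.

**(iii)** There is a vector field $h$ with $\int|h|^2d\mu\le\liminf\varepsilon^{-1}\int f_\varepsilon^2$ such that
$$\int\operatorname{div}_\Sigma X\,d\mu=-\int h\cdot X\,d\mu+\int u\operatorname{div}(\theta X)\,dx\qquad\text{for all }X\in C^1_c(\Omega;\mathbb R^n).$$

**Corollary C.** Let $n\ge2$ and let $E$ be an open set with $C^2$ boundary in $\Omega$. If $u_\varepsilon\in H^2_{\rm loc}$ and $u_\varepsilon\to2\chi_E-1$ in $L^1_{\rm loc}(\Omega)$, then
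$$\liminf_{\varepsilon\to0}(\mathcal E_\varepsilon+\mathcal W_\varepsilon)(u_\varepsilon)\ge\sigma\int_{\Omega\cap\partial E}(1+|H_{\partial E}|^2)\,d\mathcal H^{n-1}.$$
Together with [BP], this proves the modified conjecture in every dimension.

The main new estimate is an integral version of Modica's inequality [Mo]. It holds for arbitrary functions, not only for solutions.

**Theorem D.** Let $u$ be smooth, $\phi\in C_c^1$, and $s=(\varepsilon|\nabla u|-a(u)_+)_+$. Then
$$\frac1\varepsilon\int\phi^2s^2\le C_n\,\varepsilon\int\phi^2w^2+C_n\,\varepsilon^3\int|\nabla\phi|^2|\nabla u|^2 .$$

### 1.3 Method and quoted results

Mugnai and Röger [MR11] showed that a forcing term with $\varepsilon^{-1}\iint g_\varepsilon^2\le C$ can be treated by static compactness at almost every time, with no comparison principle. The multiplier $\lambda_\varepsilon$ violates this bound. We subtract from $u_\varepsilon$ a function of time that solves a linear ODE, and the resulting forcing term satisfies it. Theorem B removes the restriction $n\le3$ from their method.

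Besides textbook results, we use two theorems.

- **Preiss [Pr].** If $\mu$ is a Radon measure and $\lim_{r\to0}r^{1-n}\mu(B_r(x))$ exists in $(0,\infty)$ for $\mu$-a.e. $x$, then $\mu$ is $(n-1)$-rectifiable.
- **Menne [Me].** Let an integral varifold have locally bounded first variation, and let $M$ be a $C^2$ submanifold of the same dimension. Then the two mean curvature vectors agree almost everywhere on $M$ with respect to the weight measure of the varifold.

We also use the elementary relations
$$|\nabla G(u)|\le e,\qquad |\tfrac32G(u)-u|=\tfrac12|u\,a(u)|,\qquad u^2\le2+W(u). \tag{4}$$
They give the Modica–Mortola compactness theorem: a sequence of bounded energy subconverges in $L^2_{\rm loc}$ to some $u=2\chi_E-1$, with $G(u_\varepsilon)\to\frac\sigma2u$ in $L^1_{\rm loc}$ and
$$\mu\ge\sigma\,\mathcal H^{n-1}\llcorner\partial^*E. \tag{5}$$
Finally, the stress tensor $S=eI-\varepsilon\nabla u\otimes\nabla u$ satisfies
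$$\operatorname{div}S=w\nabla u,\qquad \operatorname{tr}S=(n-1)e-\xi. \tag{6}$$

## 2. Two integral estimates

The first estimate is of a standard type; compare [Ch, HT, RöS].

**Lemma 1.** For smooth $u$, $\phi\in C^1_c$ and $0\le\tau\le\frac14$,
$$\int_{\{|u|>1-\tau\}}\phi^2\Big(\varepsilon|\nabla u|^2+\frac{W'(u)^2}{2\varepsilon}\Big)\le4\tau\int\phi^2\varepsilon|\nabla u|^2+\varepsilon\int\phi^2w^2+4\varepsilon^3\int|\nabla\phi|^2|\nabla u|^2 .$$
The integrand on the left is at least $\phi^2e$.

*Proof.* Let $\psi(r)=-2r\min\{a(r),a(1-\tau)\}$. For $|r|>1-\tau$ we have $\psi=W'$ and $\psi'\ge1$. For $|r|<1-\tau$ we have $\psi'\ge-4\tau$. Everywhere $\psi W'\ge\psi^2$. Multiplying the definition of $w$ by $\phi^2\psi(u)$ gives
$$\int\phi^2\Big(\varepsilon\psi'|\nabla u|^2+\frac{\psi^2}\varepsilon\Big)\le\int\phi^2w\psi-2\varepsilon\int\phi\psi\nabla\phi\cdot\nabla u .$$
By Young's inequality the right side is at most
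$$\frac1{2\varepsilon}\int\phi^2\psi^2+\varepsilon\int\phi^2w^2+4\varepsilon^3\int|\nabla\phi|^2|\nabla u|^2 .$$
This proves the inequality. The last assertion follows from $W'^2=8u^2W$. ∎

**Proof of Theorem D.** By scaling we may take $\varepsilon=1$. Put $p=|\nabla u|$ and $\nu=\nabla u/p$. Let $X=s\nu$, with $X=0$ where $p=0$. The field $X$ is locally Lipschitz, because it equals $\nabla u$ minus the projection of $\nabla u$ onto the ball of radius $a(u)_+$.

Let $\bar u$ be the truncation of $u$ to $[-1,1]$. Define the locally Lipschitz fields
$$Y=(\Delta u)X-D^2u\,X,\qquad Z=Y-2\bar u\,sX .$$
Third derivatives cancel in the divergence of $Y$:
$$\operatorname{div}Y=\Delta u\operatorname{div}X-D^2u:DX .$$
We estimate $\operatorname{div}Z$ on three sets.

*The set $U=\{|u|<1,\ s>0\}$.* Write $P=I-\nu\otimes\nu$ and
$$A=p^{-1}PD^2u\,P,\qquad \kappa=\operatorname{tr}A=\operatorname{div}\nu,\qquad b=P\nabla p=P\nabla s,\qquad s_\nu=\nu\cdot\nabla s .$$
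Here $p=s+a$ and $W'=aa'$. Hence
$$\Delta u=s_\nu+a'p+p\kappa,\qquad -w=s_\nu+a's+p\kappa,\qquad \operatorname{div}X=s_\nu+s\kappa .$$
From $DX=\nu\otimes\nabla s+(s/p)PD^2u$ we get
$$D^2u:DX=(s_\nu+a'p)s_\nu+(1+s/p)|b|^2+ps|A|^2 .$$
On $U$ we have $Z=Y+a's^2\nu$, and
$$\operatorname{div}Y=(p+s)\kappa s_\nu+a'ps\kappa+ps\kappa^2-(1+s/p)|b|^2-ps|A|^2,$$
$$\operatorname{div}(a's^2\nu)=a''ps^2+2a'ss_\nu+a's^2\kappa .$$
Adding these gives the key identity
$$\operatorname{div}Z=-w\,(s_\nu+a's+s\kappa)-Q, \tag{7}$$
where
$$Q=s_\nu^2+(1+s/p)|b|^2+ps|A|^2+(a'^2-a''p)s^2 .$$
Since $p>1-u^2$, we have $a'^2-a''p=4u^2+2p\ge2$. Thus $Q\ge2s^2$.

Since $s\le p$, we have $|s_\nu+a's+s\kappa|\le CQ^{1/2}$. For the same reason, $Z=s(p\kappa\nu-b)+a's^2\nu$ satisfies $|Z|\le CpQ^{1/2}$.

*The set $O=\{|u|>1\}$.* Here $s=p$ and $X=\nabla u$. Put $Q=|D^2u|^2+2p^2$. Again $Q\ge2s^2$ and $|Z|\le CpQ^{1/2}$. Moreover
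$$\operatorname{div}Z\le(\Delta u)^2-|D^2u|^2+Cp|D^2u|,\qquad \Delta u=W'(u)-w .$$

*The remaining set.* Since $\nabla u=0$ a.e. on $\{|u|=1\}$, we have $Z=0$ a.e. outside $U\cup O$. Hence $\operatorname{div}Z=0$ a.e. there. Put $Q=0$.

In all three cases, almost everywhere,
$$Q\ge2s^2,\qquad|Z|\le CpQ^{1/2},\qquad \operatorname{div}Z\le-\tfrac12Q+Cw^2+C\mathbf 1_O\,(p^2+W'(u)^2).$$
Multiply the last inequality by $\phi^2$, integrate by parts, and use
$$2|\phi||\nabla\phi||Z|\le\tfrac14\phi^2Q+C|\nabla\phi|^2p^2 .$$
Lemma 1 with $\tau=0$ bounds the integral over $O$. The theorem follows. ∎

Pointwise, $\xi_+\le s|\nabla u|$. Theorem D and the Cauchy–Schwarz inequality therefore give
$$\int_{B_r}\xi_+\le C\,\frac\varepsilon r\int_{B_{2r}}e+C\Big(\varepsilon\int_{B_{2r}}w^2\Big)^{1/2}\Big(\int_{B_{2r}}e\Big)^{1/2}. \tag{8}$$

## 3. Proofs of Theorem B and Corollary C

### Step 0. Reductions

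Statements (i) and (ii) are local. They also identify the limits uniquely. To prove them we may therefore shrink $\Omega$ to a ball and pass to further subsequences.

Since $W'(u_\varepsilon)\in L^2_{\rm loc}$, mollifications of $u_\varepsilon$ converge in $H^2_{\rm loc}\cap L^6_{\rm loc}$. Mollifying at a sufficiently small scale, and absorbing the change of $w_\varepsilon$ into $f_\varepsilon$, we may assume that $u_\varepsilon$ is smooth.

By (6),
$$\operatorname{div}(S_\varepsilon-\theta_\varepsilon u_\varepsilon I)=j_\varepsilon:=f_\varepsilon\nabla u_\varepsilon-u_\varepsilon\nabla\theta_\varepsilon, \tag{9}$$
and $j_\varepsilon$ is bounded in $L^1$. Define
$$\gamma_\varepsilon=\big(|j_\varepsilon|+w_\varepsilon^2+\theta_\varepsilon^2+\varepsilon^3|D^2u_\varepsilon|^2\big)\,dx .$$
After shrinking $\Omega$ again, these measures are uniformly bounded. Only the last term needs an argument. Lemma 1 with $\tau=0$, together with $W'^2\le8W$ on $[-1,1]$, bounds $\varepsilon^{-1}\int W'(u_\varepsilon)^2$ locally. This bounds $\varepsilon^3\int(\Delta u_\varepsilon)^2$ locally, and the interior $H^2$ estimate applies.

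We may assume
$$\gamma_\varepsilon\rightharpoonup\gamma,\qquad|\xi_\varepsilon|\,dx\rightharpoonup\zeta\le\mu,\qquad\varepsilon\nabla u_\varepsilon\otimes\nabla u_\varepsilon\,dx\rightharpoonup M\mu .$$
The functions $w_\varepsilon$ are bounded in $L^2$. So Theorem D, (8) and Lemma 1 give
$$\varepsilon^{-1}s_\varepsilon^2\to0\quad\text{and}\quad(\xi_\varepsilon)_+\to0\quad\text{in }L^1_{\rm loc}, \tag{10}$$
$$\limsup_{\varepsilon\to0}\int_{\{|u_\varepsilon|>1-\tau\}}\phi^2\,d\mu_\varepsilon\le8\tau\int\phi^2\,d\mu . \tag{11}$$

### Step 1. Monotonicity

Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. For a fixed centre $x$ put
$$\chi_r(y)=\chi(|y-x|/r),\qquad\Theta_\varepsilon(r)=r^{1-n}\mu_\varepsilon(B_r(x)),\qquad\Phi_\varepsilon(r)=r^{1-n}\int\chi_r\,d\mu_\varepsilon .$$
Define $\Theta$ and $\Phi$ in the same way from $\mu$. For $X=\chi_r\,(y-x)$, the trace formula in (6) gives
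$$r^n\Phi_\varepsilon'(r)=-\int\chi_r\xi_\varepsilon-\int S_\varepsilon:DX+\int|\chi'|\,\frac{\varepsilon(\nabla u_\varepsilon\cdot(y-x))^2}{r|y-x|}.$$
Hence, by (9),
$$r^n\Phi_\varepsilon'(r)\ge-\int\chi_r\xi_\varepsilon-C_\chi\int_{B_r}|\theta_\varepsilon u_\varepsilon|-r\,\gamma_\varepsilon(B_r). \tag{12}$$

We use the following observation for both $\mu_\varepsilon$ and $\mu$. Suppose $\Phi'(r)\ge-k_1(r)\Theta(2r)-k_2(r)$ on $[r_1,\rho]$, where $r_1>0$, $k_i\ge0$ and $\int_{r_1}^\rho k_1\le4^{-n}$. Then
$$\max_{[r_1,\rho]}\Phi\le C_n\Theta(2\rho)+2\int_{r_1}^\rho k_2 . \tag{13}$$
To see this, call the maximum $m$. If $4r\le\rho$, then $\Theta(2r)\le2^{n-1}\Phi(4r)\le2^{n-1}m$. Otherwise $\Theta(2r)\le4^{n-1}\Theta(2\rho)$. Integration gives $m\le\Phi(\rho)+\frac14(m+\Theta(2\rho))+\int k_2$, which implies (13).

### Step 2. The lower density of $\mu$ is positive almost everywhere

Fix $\chi$, an open set $D\Subset\Omega$, and $0<d<\min\{1,\frac12\operatorname{dist}(D,\partial\Omega)\}$. Let $K\ge1$ and $\eta>0$. We discard two sets of small energy.

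*First set.* As in Allard's integral compactness theorem [Al72], discard the points $x\in D$ such that $\gamma_\varepsilon(B_r(x))>K\mu_\varepsilon(B_r(x))$ for some $r\le d$. By Besicovitch's covering theorem they have $\mu_\varepsilon$-measure at most $C/K$.

*Second set.* Tile $\mathbb R^n$ by cubes of side $\varepsilon$. Let $L_\varepsilon$ be the union of the cubes $q$ that meet $D$ and satisfy $\mu_\varepsilon(q)\le\eta\varepsilon^{n-1}$. We claim that for $0<\tau\le\frac14$ and $\eta\le\tau^2/16$,
$$\limsup_{\varepsilon\to0}\mu_\varepsilon(L_\varepsilon)\le C\tau+C_\tau\eta^{1/(n-1)}. \tag{14}$$

Rescale such a cube to unit size, so that its energy is some $m\le\eta$. Put $z=(1-\tau/2-|u|)_+$. On $\{z>0\}$ we have $a(u)\ge\tau/2$. Therefore
$$|\{z>0\}|\le8m/\tau^2\le\tfrac12,\qquad\int|\nabla z|\le2m/\tau .$$
The Sobolev–Poincaré inequality gives $\|z\|_{L^{n/(n-1)}}\le Cm/\tau$. Since $z\ge\tau/2$ on $\{|u|\le1-\tau\}$, scaling back yields
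$$|q\cap\{|u_\varepsilon|\le1-\tau\}|\le C_\tau\eta^{1/(n-1)}\,\varepsilon\,\mu_\varepsilon(q).$$
On $\{|u_\varepsilon|\le1\}$ we have $e_\varepsilon\le(2+s_\varepsilon^2)/\varepsilon$. Summing over the cubes and using (10) and (11) proves (14).

*The remaining points.* Let $\mathcal G_\varepsilon\subset D$ be the set that remains. Given $\beta>0$, choose $K$, $\tau$ and then $\eta$ so that $\limsup\mu_\varepsilon(D\setminus\mathcal G_\varepsilon)\le\beta$.

Let $x\in\mathcal G_\varepsilon$ and $\varepsilon\le r\le d/2$. By (8),
$$r^{-n}\int_{B_r}(\xi_\varepsilon)_+\le C\big(\varepsilon r^{-2}+\sqrt{K\varepsilon}\,r^{-1}\big)\Theta_\varepsilon(2r).$$
By (4), $\int_{B_r}u_\varepsilon^2\le Cr^n+\varepsilon\mu_\varepsilon(B_r)$. Hence
$$r^{-n}\int_{B_r}|\theta_\varepsilon u_\varepsilon|\le C\sqrt K\big(r^{-1/2}\Theta_\varepsilon(r)^{1/2}+\sqrt\varepsilon\,r^{-1}\Theta_\varepsilon(r)\big).$$
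Since $\sqrt\varepsilon/r\le r^{-1/2}$, inequality (12) becomes
$$\Phi_\varepsilon'(r)\ge-C\big(\varepsilon r^{-2}+Kr^{-1/2}\big)\Theta_\varepsilon(2r)-CKr^{-1/2},$$
with $C=C(n,\chi)$. So (13) applies on $[R\varepsilon,\rho]$, provided $R=R(n,\chi)\ge2\sqrt n$ is large and $K\sqrt\rho$ is small.

The cube containing $x$ lies in $B_{R\varepsilon/2}(x)$ and was not discarded. Thus
$$\eta R^{1-n}\le\Phi_\varepsilon(R\varepsilon)\le C\,\Theta_\varepsilon(2\rho)+CK\sqrt\rho .$$
Consequently there are $c,\rho_0>0$, independent of $\varepsilon$, such that
$$\mu_\varepsilon(B_{2\rho}(x))\ge c\rho^{n-1}\qquad\text{for }x\in\mathcal G_\varepsilon,\ R\varepsilon\le\rho\le\rho_0 .$$

Let $\mathcal G$ be the closed set of subsequential limits of points $x_\varepsilon\in\mathcal G_\varepsilon$. For $x\in\mathcal G$ we get $\mu(B_{2\rho}(x))\ge c\rho^{n-1}$ for all $\rho\le\rho_0$. Every open set $D'\Subset D\setminus\mathcal G$ misses $\mathcal G_\varepsilon$ for small $\varepsilon$, so $\mu(D')\le\beta$. Hence $\mu(D\setminus\mathcal G)\le\beta$. Since $\beta$ and $D$ are arbitrary, $\liminf_{r\to0}\Theta(r)>0$ at $\mu$-a.e. point.

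### Step 3. Equipartition and rectifiability

At $\mu$-a.e. $x$ there is $K\ge1$ with $\gamma(B_r(x))\le K\mu(B_r(x))$ for all small $r$. Let $\varepsilon\to0$ in (12), and use (10), $|u|=1$ and $\theta^2dx\le\gamma$. For small $r$ this gives
$$\Phi'(r)\ge r^{-n}\zeta(B_{r/2})-C_\chi Kr^{-1/2}\big(1+\Theta(2r)\big).$$
By (13), $\Phi$ is bounded near $0$, and hence so is $\Theta$. It follows that $\Phi(r)+C\sqrt r$ is nondecreasing for some $C$, so $\Phi(0+)$ exists. It also follows that
$$\int_0r^{-n}\zeta(B_{r/2})\,dr<\infty .$$

We conclude equipartition as in [Il, HT]. The last bound gives $\liminf_{r\to0}r^{1-n}\zeta(B_r)=0$. By Step 2, $d\zeta/d\mu=0$ almost everywhere. Since $\zeta\le\mu$, we get $\zeta=0$, which is (i).

Now take $\chi=1$ on $[0,\alpha]$, where $\frac12\le\alpha<1$. Then $\alpha^{n-1}\Theta(\alpha r)\le\Phi(r)\le\Theta(r)$, so $\alpha^{n-1}\limsup\Theta\le\liminf\Theta$. Letting $\alpha\uparrow1$ shows that $\lim_{r\to0}\Theta(r)$ exists in $(0,\infty)$ almost everywhere. By Preiss's theorem, $\mu=\sigma N\mathcal H^{n-1}\llcorner\Sigma$ with $\Sigma$ countably rectifiable and $N$ positive and real-valued.

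### Step 4. The tangent plane

Almost every point $x_0$ has the following properties:

- $\mu$ has an approximate tangent plane $\nu^\perp$ at $x_0$, with multiplicity $\sigma N_0$, where $N_0=N(x_0)$;
- $x_0$ is a $\mu$-Lebesgue point of $M$;
- $M_0=M(x_0)$ is symmetric and nonnegative, and has trace $1$ by (i);
- for small $r$,
$$\gamma(B_r(x_0))\le Cr^{n-1},\qquad\text{and hence}\qquad\int_{B_r(x_0)}|\theta|\le Cr^{n-1/2}. \tag{15}$$

Fix such a point. By (9), $\operatorname{div}((I-M)\mu-\theta uI)$ is a measure dominated by $\gamma$. Test it with $r^{2-n}X((\cdot-x_0)/r)$ and let $r\to0$. By (15),
$$\int_{\nu^\perp}(I-M_0):DX\,d\mathcal H^{n-1}=0\qquad\text{for all }X\in C^1_c .$$
Tangential derivatives integrate to zero, so $(I-M_0)\nu=0$. As $M_0\ge0$ has trace $1$, we obtain $M_0=\nu\otimes\nu$.

### Step 5. Integrality

Take $x_0=0$ as in Step 4. Use coordinates $y=(y',y_n)$ in which $\nu^\perp=\{y_n=0\}$. Let $\mathcal C=B_1'\times(-1,1)$, where $B'_1\subset\mathbb R^{n-1}$, and fix $0<\tau\le\frac14$.

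Choose $r_k\to0$, and then $\varepsilon_k$ sufficiently small in terms of $r_k$. Put $h_k=\varepsilon_k/r_k\to0$ and $v_k(y)=u_{\varepsilon_k}(r_ky)$. Let $e_k,\xi_k,S_k$ be the quantities associated with $v_k$ and the parameter $h_k$. Equation (9) becomes
$$\operatorname{div}(S_k-q_kI)=J_k,\qquad q_k(y)=r_k(\theta_{\varepsilon_k}u_{\varepsilon_k})(r_ky),\qquad J_k(y)=r_k^2\,j_{\varepsilon_k}(r_ky).$$
By (i), Step 4, (11) and (15), we can arrange that
$$e_k\,dy\rightharpoonup\sigma N_0\,\mathcal H^{n-1}\llcorner\{y_n=0\}, \tag{16}$$
$$\int_{\mathcal C}\big(|\xi_k|+h_k|\nabla'v_k|^2+|q_k|+|J_k|\big)\to0, \tag{17}$$
$$\int_{\mathcal C}h_k^3|D^2v_k|^2+\frac1\tau\int_{\mathcal C\cap\{|v_k|>1-\tau\}}e_k\le C_0, \tag{18}$$
with $C_0$ independent of $\tau$.

*Most vertical lines carry energy close to $\sigma N_0$.* This is Allard's strong constancy argument [Al86]; see also [DDG]. Take a cutoff $\psi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and set
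$$m_k(y')=\int\psi(y_n)\,e_k\,dy_n .$$
The first $n-1$ components of the equation give $\nabla'm_k=\operatorname{div}'F_k+g_k$, where
$$F_k=\int\psi\,(q_kI+h_k\nabla'v_k\otimes\nabla'v_k)\,dy_n,\qquad g_k=\int(\psi J_k'-\psi'h_k\partial_nv_k\nabla'v_k)\,dy_n .$$
By (16) and (17), both tend to $0$ in $L^1(B'_1)$.

Let $\omega$ be a cutoff supported in the interior of $B_1'$ and equal to $1$ on $B'_{1/2}$. Put $z_k=\omega(m_k-\sigma N_0)$. Then $z_k\to0$ in distributions, and
$$\nabla'z_k=\operatorname{div}'(\omega F_k)+\tilde g_k,$$
where $\tilde g_k$ is bounded in $L^1$ and supported in $B_1'$. With $\Gamma$ the fundamental solution of the Laplacian on $\mathbb R^{n-1}$,
$$z_k=D^2\Gamma*(\omega F_k)+\nabla\Gamma*\tilde g_k .$$

The first term tends to $0$ in distributions. It also tends to $0$ in measure, by the weak $(1,1)$ Calderón–Zygmund estimate. The second term is precompact in $L^1_{\rm loc}$, because $\nabla\Gamma\in L^1_{\rm loc}$. It tends to $0$ in distributions, and hence in $L^1_{\rm loc}$. Thus $m_k\to\sigma N_0$ in measure on $B'_{1/2}$.

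*Counting transitions on one line.* By this convergence, (16)–(18) and Chebyshev's inequality, we can choose $y_k'\in B'_{1/2}$ so that the functions $\varphi_k(t)=v_k(y'_k,h_kt)$, defined for $|t|<1/h_k$, have the following properties. With $\hat e_k=\frac12\varphi_k'^2+W(\varphi_k)$,
$$\int\hat e_k\to\sigma N_0,\qquad\int_{\{|t|\ge1/(2h_k)\}}\hat e_k\to0,\qquad\int|\varphi_k'^2-a(\varphi_k)^2|\to0,$$
$$\int\varphi_k''^2\le C_1,\qquad\int_{\{|\varphi_k|>1-\tau\}}\hat e_k\le C_1\tau .$$
The constant $C_1$ is independent of $\tau$.

The $\varphi_k$ are uniformly bounded in $C^{1,1/2}$ on unit intervals. So the functions $\varphi_k'^2-a(\varphi_k)^2$ are equicontinuous, and therefore tend to $0$ uniformly. For large $k$ it follows that $\varphi_k'\ne0$ on $\{|\varphi_k|\le1-\tau\}$.

By the energy bound, there are points $t_k^-<-1/(2h_k)$ and $t_k^+>1/(2h_k)$ at which $|\varphi_k|>1-\tau$. Each component of $[t_k^-,t_k^+]\cap\{|\varphi_k|\le1-\tau\}$ is then mapped monotonically onto $[-1+\tau,1-\tau]$. It contributes exactly $\sigma_\tau=\int_{-1+\tau}^{1-\tau}a$ to $\int|a(\varphi_k)\varphi_k'|$. Moreover
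$$0\le\hat e_k-|a(\varphi_k)\varphi_k'|\le\tfrac12|\varphi_k'^2-a(\varphi_k)^2| .$$
Therefore $\operatorname{dist}(\sigma N_0,\sigma_\tau\mathbb Z)\le C_1\tau$. Letting $\tau\to0$ shows that $N_0$ is an integer. This proves (ii).

### Step 6. The first variation

Return to the original sequence and domain. Identity (6) holds for it by approximation. By (ii), $S_\varepsilon\rightharpoonup(I-\nu\otimes\nu)\mu$, so
$$\int\operatorname{div}_\Sigma X\,d\mu-\int u\operatorname{div}(\theta X)=-\lim\int f_\varepsilon\nabla u_\varepsilon\cdot X .$$
By Cauchy–Schwarz and (ii), the right side has absolute value at most $(\liminf\varepsilon^{-1}\int f_\varepsilon^2)^{1/2}\|X\|_{L^2(\mu)}$. The Riesz representation theorem gives (iii). ∎

**Proof of Corollary C.** We may assume that the lower limit is finite and is a limit. Apply Theorem B with $\theta_\varepsilon=0$. Then $\mu/\sigma$ is an integral varifold with mean curvature $h$, and the limit is at least $\int(1+|h|^2)\,d\mu$. By (5), $\mu\ge\sigma\mathcal H^{n-1}\llcorner(\Omega\cap\partial E)$. By Menne's theorem, $h=H_{\partial E}$ almost everywhere on $\Omega\cap\partial E$. ∎

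## 4. Perturbed Allen–Cahn equations in every dimension

From now on $\Omega$ is as in Theorem A. For $n=2,3$ the next proposition is due to Mugnai and Röger [MR08, MR11], and we follow their strategy.

**Proposition 2.** Let $v_\varepsilon$ be smooth solutions of $\varepsilon\partial_tv_\varepsilon=-w(v_\varepsilon)+g_\varepsilon$, with Neumann or periodic conditions. Suppose
$$\mathcal E_\varepsilon(v_\varepsilon(0))+\varepsilon^{-1}\int_0^T\!\!\int_\Omega g_\varepsilon^2\le C .$$
Then along a subsequence:

1. $v_\varepsilon$ and $\frac32G(v_\varepsilon)$ converge to $u=2\chi_{E_t}-1$ in $C([0,T];L^1)$.
2. The energy measures converge for every $t$ to measures $\mu^t$, and $\xi(v_\varepsilon)\to0$ in $L^1_{\rm loc}$.
3. $-\varepsilon\partial_tv_\varepsilon\nabla v_\varepsilon\rightharpoonup V\mu$ and $-g_\varepsilon\nabla v_\varepsilon\rightharpoonup F\mu$, and $(\mu^t)$ is an $L^2$-flow with velocity $V=H+F$.
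4. $\partial_tu+V\cdot\nabla u=0$ as measures.

*Proof.* **Compactness.** The identity
$$\frac1\varepsilon\int g_\varepsilon^2=\int\varepsilon(\partial_tv_\varepsilon)^2+\mathcal W_\varepsilon(v_\varepsilon)+2\frac d{dt}\mathcal E_\varepsilon(v_\varepsilon)$$
bounds $\sup_t\mathcal E_\varepsilon$, $\iint\varepsilon(\partial_tv_\varepsilon)^2$ and $\int\mathcal W_\varepsilon\,dt$. Hence $G(v_\varepsilon)$ is bounded in $L^\infty(0,T;BV)$, and $\partial_tG(v_\varepsilon)$ is bounded in $L^2(0,T;L^1)$. The Arzelà–Ascoli theorem and (4) give assertion 1.

For test functions $\phi$,
$$\frac d{dt}\int\phi\,e_\varepsilon=\int\big(e_\varepsilon\partial_t\phi+\phi\,w_\varepsilon\partial_tv_\varepsilon-\varepsilon\partial_tv_\varepsilon\nabla v_\varepsilon\cdot\nabla\phi\big), \tag{19}$$
and $\iint|w_\varepsilon\partial_tv_\varepsilon|\le C$. So $t\mapsto\int\phi\,e_\varepsilon$ is bounded in $BV(0,T)$. Helly's theorem and a diagonal argument give convergence of the energy measures for every $t$.

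**Static compactness at almost every time.** By Fatou's lemma and Theorem B, $\mu^t$ is $\sigma$-integral for a.e. $t$. Let $\nu$ be its normal. For a continuous, compactly supported matrix field $\Psi(t,x)$, put
$$d_\varepsilon(t)=\int|\Psi||\xi_\varepsilon|\,dx+\Big|\int\Psi:\varepsilon\nabla v_\varepsilon\otimes\nabla v_\varepsilon\,dx-\int\Psi:\nu\otimes\nu\,d\mu^t\Big| .$$
These functions are uniformly bounded. For each $L$, Theorem B gives $d_\varepsilon\mathbf 1_{\{\mathcal W_\varepsilon\le L\}}\to0$ at a.e. $t$. The set of times with $\mathcal W_\varepsilon>L$ has measure at most $C/L$. Hence $\int d_\varepsilon\,dt\to0$. This proves assertion 2, and shows that $\varepsilon\nabla v_\varepsilon\otimes\nabla v_\varepsilon\rightharpoonup\nu\otimes\nu\,\mu$ in space-time.

**The motion law.** Suppose $\varepsilon^{-1}\iint b_\varepsilon^2\le C$. By Cauchy–Schwarz, a subsequence of $b_\varepsilon\nabla v_\varepsilon$ converges to a measure $B\mu$ with
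$$\Big|\int X\cdot B\,d\mu\Big|\le\Big(\liminf\frac1\varepsilon\iint b_\varepsilon^2\Big)^{1/2}\|X\cdot\nu\|_{L^2(\mu)} \tag{20}$$
for all continuous, compactly supported $X$. Thus $B\in L^2(\mu)$ and $B$ is normal.

Apply this with $b_\varepsilon=-\varepsilon\partial_tv_\varepsilon$, $w_\varepsilon$ and $-g_\varepsilon$, and call the limits $V$, $H$ and $F$. By (6), $H$ is the mean curvature of $\mu^t$ for a.e. $t$. The equation gives $V=H+F$, and (19) gives (1). This proves assertion 3.

**Transport.** Let $\{\rho=0\}$ be a piece of a $C^1$ hypersurface in space-time, with $\nabla_{t,x}\rho\neq0$. Take $\beta\in C^1_c(\mathbb R)$ with $\beta'(0)=1$. Insert $\phi\,r\beta(\rho/r)$ in (1) and let $r\to0$. This yields
$$\int_{\{\rho=0\}}\phi\,(1,V)\cdot\nabla_{t,x}\rho\,d\mu=0 .$$
So $(1,V)$ is tangent to every $C^1$ hypersurface, $\mu$-a.e. on it.

Next, $|\nabla_{t,x}u|\ll\mu$. For the spatial derivatives this is (5). For the time derivative it follows from
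$$\limsup\Big|\iint\phi\,\partial_tG(v_\varepsilon)\Big|\le C\|\phi\|_{L^2(\mu)} .$$
By De Giorgi's structure theorem, $\nabla_{t,x}u$ is carried by countably many $C^1$ hypersurfaces and is normal to them. Hence $(1,V)\cdot\nabla_{t,x}u=0$, which is assertion 4. ∎

## 5. Proof of Theorem A

Equation (2) conserves $\int u_\varepsilon$. It follows that
$$\mathcal E_\varepsilon(u_\varepsilon(t))+\int_0^t\!\!\int\varepsilon(\partial_tu_\varepsilon)^2=\mathcal E_\varepsilon(u_\varepsilon(0)). \tag{21}$$
In particular $\|u_\varepsilon\|_2\le C$ and $\|a(u_\varepsilon)\|_2\le C\sqrt\varepsilon$ at all times. Since $W'=-2ua$,
$$|\lambda_\varepsilon(t)|\le C\varepsilon^{-1/2}. \tag{22}$$

### Step 1. An $L^2$ bound on the multiplier

This bound goes back to [BS]; see also [Ch]. We claim that for small $\varepsilon$ and each $t$ there is $X\in C^1_c(\Omega;\mathbb R^n)$ with
$$\|X\|_{C^1}\le C,\qquad\int u_\varepsilon(t)\operatorname{div}X=1. \tag{23}$$
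Otherwise, Modica–Mortola compactness would give a limit with values in $\{\pm1\}$, zero gradient, and mean in $[-m_0,m_0]$. This is impossible because $\Omega$ is connected.

By (2), $w_\varepsilon=\lambda_\varepsilon-\varepsilon\partial_tu_\varepsilon$. So (6) and (23) give
$$\lambda_\varepsilon=\int S_\varepsilon:DX-\int\varepsilon\partial_tu_\varepsilon\,X\cdot\nabla u_\varepsilon .$$
Thus $\lambda_\varepsilon^2\le C+C\int\varepsilon(\partial_tu_\varepsilon)^2$. By (21), $\lambda_\varepsilon$ is bounded in $L^2(0,T)$, and we may assume $\lambda_\varepsilon\rightharpoonup\lambda$.

### Step 2. Removing the bulk response

The outer expansions in [RuS, CHL] indicate that $u_\varepsilon\approx\pm1+\varepsilon\lambda_\varepsilon/4$ away from the interface. We have no suitable bound on $\lambda_\varepsilon'$, so we subtract a smoothed version of this correction. Define
$$\varepsilon\delta_\varepsilon'+\frac4\varepsilon\delta_\varepsilon=\lambda_\varepsilon,\qquad\delta_\varepsilon(0)=0,\qquad\ell_\varepsilon=\frac{4\delta_\varepsilon}\varepsilon,\qquad v_\varepsilon=u_\varepsilon-\delta_\varepsilon(t).$$
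The function $\ell_\varepsilon$ is the convolution of $\lambda_\varepsilon$ with the probability density $4\varepsilon^{-2}\exp(-4t/\varepsilon^2)\mathbf 1_{t>0}$. By Step 1 and (22),
$$\ell_\varepsilon\rightharpoonup\lambda\ \text{ in }L^2(0,T),\qquad|\delta_\varepsilon|\le C\sqrt\varepsilon .$$

Since $\|a(v_\varepsilon)-a(u_\varepsilon)\|_2\le C|\delta_\varepsilon|$, we have $\|a(v_\varepsilon)\|_2\le C\sqrt\varepsilon$. As $\nabla v_\varepsilon=\nabla u_\varepsilon$, it also follows that
$$\|e(v_\varepsilon)-e(u_\varepsilon)\|_1+\|\xi(v_\varepsilon)-\xi(u_\varepsilon)\|_1\le C\sqrt\varepsilon\,|\ell_\varepsilon(t)|. \tag{24}$$
The right side tends to $0$ in $L^2(0,T)$, and for a.e. $t$ along a subsequence.

Now use the identity
$$W'(v+\delta)=W'(v)+4\delta-6a(v)\delta+6v\delta^2+2\delta^3 .$$
The ODE cancels both $\lambda_\varepsilon$ and the term $4\delta$. We obtain
$$\varepsilon\partial_tv_\varepsilon=-w(v_\varepsilon)+g_\varepsilon,\qquad g_\varepsilon=\frac{\ell_\varepsilon}2\big(3a(v_\varepsilon)-3\delta_\varepsilon v_\varepsilon-\delta_\varepsilon^2\big).$$
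The bracket has $L^2(\Omega)$ norm at most $C\sqrt\varepsilon$. Hence
$$\frac1\varepsilon\int_0^T\!\!\int_\Omega g_\varepsilon^2\le C\int_0^T\ell_\varepsilon^2\,dt\le C .$$
Also $v_\varepsilon(0)=u_\varepsilon(0)$, and $v_\varepsilon$ satisfies the same boundary conditions. So Proposition 2 applies to $v_\varepsilon$.

### Step 3. The limit

Proposition 2, conservation of mass, (5) and (24) give (a) and (b).

To identify $F$, write
$$g_\varepsilon\nabla v_\varepsilon=\ell_\varepsilon\nabla\Big(\tfrac32G(v_\varepsilon)-\tfrac34\delta_\varepsilon v_\varepsilon^2-\tfrac12\delta_\varepsilon^2v_\varepsilon\Big).$$
The bracket converges to $u=2\chi_{E_t}-1$ in $C([0,T];L^1)$, and $\ell_\varepsilon\rightharpoonup\lambda$. Therefore
$$F\mu=-\lambda\nabla u=2\lambda\,\nu_{E_t}\,\mathcal H^{n-1}\llcorner\partial^*E_t\,dt .$$
This proves (c).

The transport equation in (d) is assertion 4 of Proposition 2. Test it with $\phi(t)\omega_k(x)$, where the cutoffs $\omega_k$ increase to $1$. Since $|E_t|$ is constant, dominated convergence gives $\int_{\partial^*E_t}V\cdot\nu_{E_t}\,d\mathcal H^{n-1}=0$ for a.e. $t$. Inserting (c) gives the formula for $\lambda$.

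Finally, $\delta_\varepsilon'=\partial_tu_\varepsilon-\partial_tv_\varepsilon$, so $\varepsilon\int_0^T\delta_\varepsilon'^2\le C$. For $X\in C_c^1$ it follows that
$$\iint\varepsilon\delta_\varepsilon'\,X\cdot\nabla u_\varepsilon=-\iint\varepsilon\delta_\varepsilon'\,u_\varepsilon\operatorname{div}X\to0 .$$
Thus $-\varepsilon\partial_tu_\varepsilon\nabla u_\varepsilon\rightharpoonup V\mu$ as well. Apply (20) on $(0,t)\times\Omega$ with $b_\varepsilon=-\varepsilon\partial_tu_\varepsilon$, and pass to the limit in (21). This proves (e). ∎

## 6. A consequence for the Cahn–Hilliard equation

For the Cahn–Hilliard equation, Chen [Ch] proved in all dimensions that the positive part of $\xi_\varepsilon$ vanishes in the limit. Equipartition and integrality follow from [To] when $n\le3$. The term $\theta_\varepsilon$ in Theorem B removes this restriction.

**Corollary E.** Let $n\ge2$. Let $u_\varepsilon$ be smooth solutions of $\partial_tu_\varepsilon=\Delta w_\varepsilon$ satisfying (3), with periodic conditions or Neumann conditions for $u_\varepsilon$ and $w_\varepsilon$. Then $\xi_\varepsilon\to0$ in $L^1_{\rm loc}((0,T)\times\Omega)$. For a.e. $t$ there are subsequences on which $\|w_\varepsilon(t)\|_{H^1}$ is bounded, and along any of them every limit of the energy measures is $\sigma$-integral.

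*Proof.* The mass is conserved, the energy decreases, and $\iint|\nabla w_\varepsilon|^2\le\Lambda$. Let $\bar w_\varepsilon$ be the spatial mean of $w_\varepsilon$. For $X$ as in (23), identity (6) and Poincaré's inequality give
$$\int S_\varepsilon:DX=\int u_\varepsilon\operatorname{div}(w_\varepsilon X)=\bar w_\varepsilon+O(\|\nabla w_\varepsilon\|_2).$$
So $w_\varepsilon$ is bounded in $L^2(0,T;H^1)$. Fatou's lemma and Theorem B with $f_\varepsilon=0$ give the second assertion. For the first, split the times according to whether $\|w_\varepsilon(t)\|_{H^1}\le L$, as in the proof of Proposition 2. ∎
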